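# On strong positive recurrence and exponential mixing of maximal measures for flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study flows built over countable topological Markov chains. We show that the maximal measure of a strongly positive recurrent flow is exponentially mixing when the law of its temporal distance has polynomial Fourier decay, and we give a scaling condition which implies this decay. We deduce exponential mixing of the geodesic flow, for its measure of maximal entropy, on all strongly positive recurrent hyperbolic manifolds, on strongly positive recurrent surfaces of pinched negative curvature, and on all closed nonpositively curved surfaces of negative Euler characteristic.

## Introduction

Vere-Jones [VJ] divided connected countable graphs into transient, null recurrent and positive recurrent ones. By a theorem of Gurevich [Gu], it is in the last class that the Markov chain carries a measure of maximal entropy, or *maximal measure*. Ruette [Ru] studies the smaller class of *strongly positive recurrent* (SPR) graphs, in which first return loops are exponentially fewer than loops (see also [GS, Sa1]). She proves that a graph is SPR when its local entropy is smaller than its entropy. Her aim is to understand the maximal measures of smooth systems that are not uniformly hyperbolic.

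In discrete time this class has turned out to be the right one. The maximal measure of an SPR chain is exponentially mixing up to a period [VJ, CS]. Buzzi, Crovisier and Sarig [BCS] transferred this to all $C^\infty$ surface diffeomorphisms with positive entropy, and the SPR property has since been obtained in higher dimension under entropy gap conditions [BLT, DL].

For flows, strong positive recurrence is not enough, even over a finite graph [Rue, Po]. One needs cancellations in the flow direction, which come from Dolgopyat's method [Do]; see [Na, St, TZ] for compact uniformly hyperbolic sets and [AGY] for smooth measures over a countable alphabet. This method relies on a doubling property of the measure, which may fail for a maximal measure over a countable alphabet. The difficulty was overcome for geometrically finite manifolds of constant curvature by Li and Pan [LP], and for locally symmetric ones by Khalil [Kh], using the structure of the cusps.

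Two natural classes remained.

- Schapira and Tapie [ST] defined SPR manifolds of negative curvature, by analogy with graphs. These include the geometrically finite hyperbolic manifolds and many manifolds of infinite topological type. Their maximal measure is exponentially recurrent [GST]. Representation theory gives a rate of mixing in constant curvature when the entropy is large and the Laplacian has a spectral gap [MO].
- On a closed nonpositively curved surface of negative Euler characteristic, the maximal measure is unique [Kn], mixing [Ba] and Bernoulli [LLS].

To our knowledge, exponential mixing was not known in general in either class. We prove it for all SPR hyperbolic manifolds, for SPR surfaces of pinched negative curvature with bounded gradient, and for all the closed surfaces above (Theorem 3.1). This follows from two results on countable Markov chains, which use no doubling property. The first reduces exponential mixing to the decay of a single oscillatory integral (Theorem 2.1). The second proves this decay under a scaling condition (Theorem 2.4).

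Several ideas come from earlier work. Deducing a spectral gap from a bilinear estimate is the idea of Dyatlov and Zahl [DZ]. Our induction on scales adapts the one of Dyatlov and Jin [DJ], with weights that replace the regularity of the measure. The passage to correlations follows Pollicott [Po]. Our Markov rectangle is a variant of the nice sets of Rivera-Letelier [RL], and the change of alphabet in Section 3.4 is close to a construction of Climenhaga [Cl].

Section 1 gathers the definitions and the results that we quote. Section 2 deals with flows over Markov chains, and Section 3 with geodesic flows.

## 1 Background

The letters $C,c$ denote positive constants which may change from line to line, and $f\asymp g$ means $C^{-1}g\le f\le Cg$.

### 1.1 Loops and flows

Let $\mathcal A$ be the set of first return loops at a vertex $u$ of a connected graph. The paths that visit $u$ infinitely often in both directions form the full shift $(\Sigma,\sigma)$, $\Sigma=\mathcal A^{\mathbb Z}$. From now on $\mathcal A$ is any finite or countable alphabet with at least two letters.

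A point $z\in\Sigma$ has a past $x=(\dots,z_{-1})\in\Sigma^-$ and a future $y=(z_0,z_1,\dots)\in\Sigma^+$. A word $w$ has $|w|$ letters. The cylinder $[w]$ is the set of futures beginning with $w$, or of pasts ending with $w$. Fix $\theta\in(0,1)$ and put $d(y,y')=\theta^n$, where $n$ is the length of the longest common prefix.

A *roof* is a function $\tau$ on $\Sigma^+$ such that $\inf\tau>0$ and $|\tau(ay)-\tau(ay')|\le Cd(y,y')$ for all letters $a$. Let $\tau_n$ be its Birkhoff sums. Fix a future $y_*$ and write $\tau(w)=\tau_{|w|}(wy_*)$. Then $|\tau_{|w|}(wy)-\tau(w)|\le C$. We denote by $\phi^t$ the suspension flow on $\{(z,u): 0\le u<\tau(y)\}$. Its entropy $h$, assumed finite, is the critical exponent of $\sum_w e^{-s\tau(w)}$.

**Definition 1.1.** The flow is *strongly positive recurrent* if $\sum_{a\in\mathcal A}e^{-s\tau(a)}<\infty$ for some $s<h$.

When $\tau(a)$ is the length of the loop $a$, this is the condition $R<L_{uu}$ of [Ru]. Put
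$$\mathcal L_sf(y)=\sum_a e^{-s\tau(ay)}f(ay).$$
The following facts are standard [AD, MU, Sa2, BI].

**Theorem 1.2.** *Suppose that the flow is SPR.*

1. *There is a unique invariant probability $\nu$ on $\Sigma$ such that*
$$\nu[w]\asymp e^{-h\tau(w)}.\tag{1}$$
*It is ergodic, and its normalized suspension $\mu$ is the maximal measure of the flow.*
2. *On bounded Lipschitz functions, $\mathcal L_s$ is analytic near $\{\operatorname{Re}s\ge h\}$. If $\operatorname{Re}s=h$, its essential spectral radius is at most $\theta$.*
3. *The operator $\mathcal L_h$ has the simple eigenvalue $1$, with an eigenfunction $\varrho\asymp1$, and $L=\varrho^{-1}\mathcal L_h\varrho$ is the transfer operator of $\nu$. The eigenvalue of $\mathcal L_s$ which continues $1$ has derivative $-\int\tau\,d\nu$ at $s=h$.*

Let $\nu^\pm$ be the laws of the future and of the past. By (1), conditionally on $[w]$, the rest of the sequence has a density $\asymp1$ with respect to $\nu^\pm$. The sums $Z_n(s)=\sum_{|w|=n}e^{-s\tau(w)}$ are continuous at $h$ and satisfy $Z_n(h)\asymp1$ and $Z_{n+n'}\le CZ_nZ_{n'}$. Hence for every $\delta>0$ there is $\varepsilon>0$ such that
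$$Z_n(s)\le C_\delta e^{\delta n}\qquad(s\ge h-2\varepsilon).\tag{2}$$

For a function $A$ on the suspension, $\|A\|$ is the least upper bound of $|A|$ and of the ratios
$$\frac{|A(z,u)-A(z',u')|}{\theta^n+|u-u'|},\qquad z_i=z'_i\text{ for }|i|\le n,\quad n\geq 0.$$
We call $\mu$ *exponentially mixing* if
$$\Big|\int A\cdot B\circ\phi^t\,d\mu-\int A\,d\mu\int B\,d\mu\Big|\le C\|A\|\|B\|e^{-ct}\qquad(t\ge0).$$

### 1.2 Temporal distance

For a word $v$, put $F(v,y)=\tau_{|v|}(vy)-\tau(v)$. These functions of $y$ are uniformly bounded and uniformly Lipschitz. Along the suffixes $v$ of a past $x$ they converge to a limit $F(x,y)$, with an error at most $C\theta^{|v|}$. The *temporal distance* is
$$\Delta(x,x';y,y')=F(x,y)-F(x,y')-F(x',y)+F(x',y').$$
Its integrals are taken against $\nu^-\otimes\nu^-\otimes\nu^+\otimes\nu^+$. Put $\Delta_w(x,x';y,y')=\Delta(x,x';wy,wy')$. The definitions give
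$$|\Delta_w|\le C\theta^{|w|},\qquad \Delta(xv,x'v;wy,wy')=\Delta_{vw}(x,x';y,y').\tag{3}$$

### 1.3 Geodesic flows

Let $M=X/\Gamma$ be a complete smooth Riemannian manifold, with $X$ simply connected and $\Gamma$ non-elementary. We consider three cases.

- **(H)** $M$ has curvature $-1$ and any dimension.
- **(S)** $M$ is a surface with curvature $-\kappa^2\le K\le-1$, and $\nabla K$ is bounded.
- **(N)** $M$ is a closed surface with $K\le0$ and negative Euler characteristic.

In each case $X$ is Gromov hyperbolic. Fix $o\in X$, put $\|\gamma\|=d(o,\gamma o)$, and let $h$ be the critical exponent of $\sum_\Gamma e^{-s\|\gamma\|}$.

Let $B_R$ be the closed ball of radius $R$ about $o$. Let $\Gamma_R$ consist of the identity and of the $\gamma$ such that some geodesic segment from $B_R$ to $\gamma B_R$ has its interior outside $\Gamma B_R$. As $R\to\infty$, the critical exponent of $\Gamma_R$ tends to the *entropy at infinity* $h_\infty$, which does not depend on $o$. The manifold is *strongly positive recurrent* if $h_\infty<h$ [ST]. In case (N) this always holds, since $\Gamma_R$ is finite for large $R$.

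For $\eta\in\partial X$, put $\beta_\eta(p,q)=\lim_{r\to\eta}\big(d(p,r)-d(q,r)\big)$, and define the cocycle $\beta(\gamma,\eta)=\beta_\eta(\gamma^{-1}o,o)$. A unit vector based at $p$, on a geodesic from $\xi$ to $\eta$, has the *time coordinate* $t=\beta_\eta(o,p)$. Applying $\gamma$ adds $\beta(\gamma,\eta)$ to this coordinate.

We use the following results ([ST, Ro, OP] in cases (H) and (S), [Kn] in case (N)).

**Theorem 1.3.** *Suppose that $M$ is SPR. There is a non-atomic probability $\lambda$, whose support is the limit set, with the following properties.*

1. *$\lambda(\gamma E)=\int_Ee^{-h\beta(\gamma,\eta)}d\lambda(\eta)$ for all Borel sets $E$.*
2. *For large $R$, the shadow of $\gamma B_R$ seen from $o$ has measure $\asymp e^{-h\|\gamma\|}$.*
3. *Almost every pair $(\xi,\eta)$ is joined by a unique geodesic. The measure $e^{2h(\xi|\eta)_o}d\lambda(\xi)d\lambda(\eta)dt$, where $(\xi|\eta)_o$ is the Gromov product, descends to a finite ergodic measure on $T^1M$. Its normalization $m_\Gamma$ is the unique maximal measure of the geodesic flow $g^t$.*

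## 2 Mixing of strongly positive recurrent flows

In this section the flow $\phi^t$ is SPR.

### 2.1 A criterion for exponential mixing

**Theorem 2.1.** *Suppose that $\int e^{ib\Delta}=O(|b|^{-c})$ for some $c>0$ as $|b|\to\infty$. Then the maximal measure is exponentially mixing.*

*Proof.* **Step 1: a bilinear bound.** The operator $T:L^2(\nu^+)\to L^2(\nu^-)$ with kernel $e^{ibF}$ satisfies
$$\|T\|^4\le\operatorname{tr}(T^*T)^2=\int e^{ib\Delta}.\tag{4}$$
Let $s=a+ib$ with $|a-h|\le1$ and $|b|\geq 1$. Since $F$ is bounded, we can write $e^{-aF}=\int\psi_a(t)e^{itF}dt$, with $\psi_a$ in a bounded set of Schwartz functions. By (4), the operator with kernel $e^{-sF}$ therefore has norm at most $C|b|^{-c}$, for a new $c>0$ which we may take at most $1$.

**Step 2: large frequencies.** Let $\delta>0$, take $\varepsilon$ as in (2), and suppose $|a-h|\le\varepsilon$. Put $\|f\|_b=\|f\|_\infty+\operatorname{Lip}(f)/|b|$. Termwise estimates give
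$$\|\mathcal L_s^nf\|_\infty\le Ce^{\delta n}\|f\|_\infty,\qquad
\operatorname{Lip}(\mathcal L_s^nf)\le Ce^{\delta n}\big(|b|\|f\|_\infty+\theta^n\operatorname{Lip}f\big).\tag{5}$$
We have
$$\mathcal L_s^{2n}f(y)=\sum_{|v|=|w|=n}e^{-s\tau(v)}e^{-s\tau_n(wy)}e^{-sF(v,wy)}f(vwy).$$
Replace $f(vwy)$ by $f(vy_*)$, and replace $e^{-sF(v,wy)}$ by the average of $e^{-sF}$ over $[v]\times[w]$. The total error is at most $Ce^{2\delta n}|b|\theta^n\|f\|_b$. The new sum equals $\iint f_1(x)f_2(y')e^{-sF(x,y')}d\nu^-d\nu^+$, where
$$f_1=\frac{e^{-s\tau(v)}f(vy_*)}{\nu[v]}\ \text{ on }[v],\qquad f_2=\frac{e^{-s\tau_n(wy)}}{\nu[w]}\ \text{ on }[w].$$
By (1), $\|f_1\|_2\|f_2\|_2\le CZ_n(2a-h)\|f\|_\infty$. Step 1 and (2) then give
$$\|\mathcal L_s^{2n}f\|_\infty\le Ce^{2\delta n}(|b|^{-c}+|b|\theta^n)\|f\|_b.$$
Combining this with (5), we get
$$\|\mathcal L_s^{3n}\|_b\le Ce^{3\delta n}(|b|^{-c}+|b|\theta^n).$$
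Take $n=\lceil2\log|b|/|\log\theta|\rceil$, and fix $\delta$ small. The last bound is then at most $1/2$ for large $|b|$. Using (5) for the intermediate powers, we find that the norm of $(1-\mathcal L_s)^{-1}$ grows at most polynomially in $|b|$ in the strip $|a-h|\le\varepsilon$.

**Step 3: bounded frequencies.** Put $L_s=\varrho^{-1}\mathcal L_{h+s}\varrho$, so that $L_sf=L(e^{-s\tau}f)$. Suppose that $1$ is in the spectrum of $L_{ib}$ for some $b\ne0$. By Theorem 1.2 it is an eigenvalue, say $L_{ib}f=f$. Then $|f|\le L|f|$, so $|f|$ is constant and $e^{-ib\tau}f=f\circ\sigma$. It follows that $e^{-ibF(x,y)}=f(y)/f(y_*)$. Hence $e^{ikb\Delta}\equiv1$ for every integer $k$, which contradicts the hypothesis.

We may therefore reduce $\varepsilon$ so that $(1-L_s)^{-1}$ is meromorphic near the strip $|\operatorname{Re}s|\le\varepsilon$, has polynomial growth, and has a single pole. This pole is simple and lies at $0$. Its residue is a multiple of $f\mapsto\int f\,d\nu$. We also require $\int e^{2\varepsilon\tau}d\nu<\infty$.

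**Step 4: correlations.** Let $\|A\|,\|B\|\le1$ and $\int A\,d\mu=0$. Put $\rho(t)=\int A\cdot B\circ\phi^td\mu$. For $k\ge0$, define $A^k,B^k$ by replacing the letters $z_i$, $i<-k$, with a fixed letter, and subtract from $A^k$ its mean. Their correlation $\rho_k$ satisfies $|\rho-\rho_k|\le C\theta^k$.

For $\operatorname{Re}s>0$, write
$$\int\tau\,d\nu\cdot\int_0^\infty e^{-st}\rho_k(t)\,dt=\sum_{n\ge0}I_n(s),$$
where $I_n$ is the contribution of the orbit segments which cross the roof $n$ times. These segments last at most $\tau_{n+1}$. So, by (1), $I_n$ is holomorphic and bounded by $C^{n+1}$ in the strip. For $n\ge1$,
$$I_n=\int e^{-s\tau_n}A_s\cdot B_s\circ\sigma^n\,d\nu,\qquad A_s=\int_0^\tau e^{su}A^k\,du,\qquad B_s=\int_0^\tau e^{-su}B^k\,du.$$
The functions $P=(e^{-s\tau}A_s)\circ\sigma^k$ and $Q=e^{-s\tau_k}\cdot B_s\circ\sigma^k$ depend only on the future. Composing the integrand with $\sigma^k$, we obtain
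$$\sum_{n>k}I_n=\int(1-L_s)^{-1}(L^{k+1}P)\cdot Q\,d\nu.$$

In the strip, $\|Q\|_1\le C^{k+1}$. If $v$ has $k+1$ letters and ends with $a$, then $y\mapsto P(vy)$ has Lipschitz norm at most $C(1+|s|)\tau(a)e^{\varepsilon\tau(a)}$. So the Lipschitz norm of $L^{k+1}P$ is at most $C(1+|s|)$. At $s=0$ we have $\int P\,d\nu=0$, which cancels the pole. Thus the Laplace transform of $\rho_k$ is holomorphic in the strip and bounded by $C^{k+1}(1+|s|)^C$.

Convolve $\rho_k$ with a smooth probability density supported in $[0,r]$, obtained by rescaling a fixed one, where $r\leq 1$. Moving the inversion contour to $\operatorname{Re}s=-\varepsilon$ bounds the convolution by $C^{k+1}r^{-C}e^{-\varepsilon t}$. Moreover $\rho$ is Lipschitz, because $\int|B\circ\phi^u-B|\,d\mu\le Cu$. Therefore, for $t\ge1$,
$$|\rho(t)|\le C\big(\theta^k+r+C^kr^{-C}e^{-\varepsilon t}\big).$$
Take $k=\lfloor ct\rfloor$ and $r=e^{-ct}$ with $c$ small. ∎

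### 2.2 Fourier decay of the temporal distance

**Definition 2.2.** The roof is *conformally non-integrable* if there is a real function $\ell$ on words, zero on the empty word, such that for all nonempty words $v,w$ and all letters $a$,
$$|\ell(vw)-\ell(v)-\ell(w)|\le C,\qquad \ell(a)\le C\tau(a),\tag{6}$$
$$\sup|\Delta_w|\le Ce^{-\ell(w)},\qquad\int|\Delta_w|\ge ce^{-\ell(w)}.\tag{7}$$

Assume this property. By (3) and (7), $\ell(w)\ge c|w|-C$. By (6), a sequence then has a bounded number of prefixes with $\ell$ in any given unit interval. Since the flow is SPR, $\nu\{\ell(z_0)>k\}\le Ce^{-\varepsilon k}$ for some $\varepsilon>0$.

Fix $T\ge1$ and $D>0$. The *cell of level $j$* of a future is $[w]$, where $w$ is its shortest prefix with $\ell(w)\ge jT$. This cell is *bad* if $\ell(w)>jT+D$, and *good* otherwise. Cells of pasts are defined in the same way with suffixes. A cell is always considered together with its level.

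**Lemma 2.3.** *There are $D,c'>0$ such that, for all $T\ge1$ and all $m$, the futures having more than $m/10$ bad cells among the levels $0,\dots,m-1$ have measure at most $e^{-c'm}$. The same holds for pasts.*

*Proof.* Condition on a cell $[w]$. Let $jT$ be the first threshold larger than $\ell(w)$, and let $O$ be the amount by which $\ell$ exceeds $jT$ when it first reaches it. If $O>k$, some prefix $w'$ with $\ell(w')<jT$ is followed by a letter $a$ with $\ell(a)>jT-\ell(w')+k-C$. Hence
$$\nu(O>k\mid[w])\le Ce^{-\varepsilon k}\sum_{w':\,\ell(w')<jT}\nu([w']\mid[w])\,e^{-\varepsilon(jT-\ell(w'))}\le Ce^{-\varepsilon k}.$$
The last step uses the bound on the number of prefixes in a unit interval.

The new word accounts for at most $W=(1+O)1_{\{O>D\}}$ bad levels. The conditional expectation of $e^{\varepsilon W/2}$ is at most $1+Ce^{-\varepsilon D/2}$, which is less than $e^{\varepsilon/40}$ for large $D$. At most $m$ successive words are involved, so Markov's inequality gives the result with $c'=\varepsilon/40$. ∎

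**Theorem 2.4.** *If the roof of an SPR flow is conformally non-integrable, then $\int e^{ib\Delta}=O(|b|^{-c})$ for some $c>0$, and the maximal measure is exponentially mixing.*

*Proof.* Fix $D$ as in Lemma 2.3. Choose $C_1$ such that $|\Delta_{vw}|\le C_1e^{-\ell(v)-\ell(w)}$ for all words. Let $T_0$ be a large constant, chosen below. For large $|b|$ we can write $C_1|b|=e^{(m-1)T}$, with $T\in[T_0,2T_0]$ and $m\ge2$ an integer. Put $\rho=e^{-T}$ and $\Phi=bF$. If $I\subset\Sigma^-$ and $J\subset\Sigma^+$ are cells of levels $i$ and $j$, then (3) gives
$$|b\Delta|\le\rho^{\,i+j-m+1}\quad\text{on }I^2\times J^2.\tag{8}$$

**Step 1: gain at one scale.** Let $i+j=m-1$. Let $N(I,J)\le1$ be the norm of the operator with kernel $e^{i\Phi}$ between the $L^2$ spaces of the conditional measures on $J$ and $I$. As in (4), $N(I,J)^4$ is at most the average of $\cos(b\Delta)$ over $I^2\times J^2$.

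On this set $|b\Delta|\le1$. If both cells are good, then by (1), (3), (6) and (7) the average of $|b\Delta|$ is at least a constant times $e^{-2D}$. In that case $N(I,J)\le1-2c_1$, where $c_1>0$ does not depend on $T$.

Choose $T_0$ so that $4\sqrt\rho\le c_1$. Let $\chi$ equal $1$ on bad cells and $0$ on good cells. Then in all cases
$$N(I,J)+4\sqrt\rho\le\exp\big(-c_1+2c_1\chi(I)+2c_1\chi(J)\big).\tag{9}$$

**Step 2: passing to the next scale.** Choose points $x_I\in I$ and $y_J\in J$. Let $f$ be a measurable function on $\Sigma^+$ with $|f|\le1$, and put
$$f_J(x)=\frac1{\nu^+(J)}\int_Je^{i\Phi(x,y)-i\Phi(x,y_J)}f(y)\,d\nu^+(y).$$
For $I$ of level $i$, let $\operatorname{Lip}_I(g)$ be the least $\Lambda$ such that $g$ oscillates by at most $\Lambda\rho^{k-i}$ on every cell of level $k\in[i,m]$ inside $I$. When the levels of $I$ and $J$ add up to $m$, put
$$H(I,J)=\max\Big(\sup_I|f_J|,\ \rho^{-1/2}\operatorname{Lip}_I(f_J)\Big).$$

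Now fix $I,J$ with $i+j=m-1$. Let $I'\subset I$ and $J'\subset J$ range over the cells of the next level, and let $\mathbb E$ denote conditional averages. Put $\mathcal H=(\mathbb E_{J'}H(I,J')^2)^{1/2}$. We claim that
$$\big(\mathbb E_{I'}H(I',J)^2\big)^{1/2}\le\big(N(I,J)+4\sqrt\rho\big)\,\mathcal H.\tag{10}$$

We start from the identity
$$f_J(x)=\mathbb E_{J'}\big[e^{i\Phi(x,y_{J'})-i\Phi(x,y_J)}f_{J'}(x)\big].\tag{11}$$
By (8), the phase in (11) has $\operatorname{Lip}_{I'}\le\rho$. Also $\operatorname{Lip}_{I'}(f_{J'})\le\rho^{3/2}H(I,J')$. Hence $\operatorname{Lip}_{I'}(f_J)\le2\rho\mathcal H$, and so
$$H(I',J)\le|f_J(x)|+2\sqrt\rho\,\mathcal H\qquad\text{for every }x\in I'.$$

Next we make two replacements in (11). We replace $f_{J'}(x)$ by $f_{J'}(x_I)$, with an error at most $\sqrt\rho\,H(I,J')$. We replace $\Phi(x,y_{J'})$ by $\Phi(x,y)-\Phi(x_I,y)+\Phi(x_I,y_{J'})$ and average over $y\in J'$; by (8) this changes the phase by at most $\rho$. We obtain
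$$|f_J(x)|\le\big|\mathbb E_{y\in J}\,e^{i\Phi(x,y)}q(y)\big|+2\sqrt\rho\,\mathcal H\qquad(x\in I),$$
where $q$ does not depend on $x$ and $|q|\le H(I,J')$ on $J'$. Taking the $L^2$ norm over $I$ proves (10).

**Step 3: iteration.** For a cell $I$ of level $i$, let $n(I)$ be the number of bad cells of levels $0,\dots,i-1$ which contain it. Define $n(J)$ likewise. Put
$$S_i=\sum\nu^-(I)\nu^+(J)\,e^{4c_1(n(J)-n(I))}H(I,J)^2,$$
the sum being over $I$ of level $i$ and $J$ of level $m-i$. Since $n(I')=n(I)+\chi(I)$ and $n(J')=n(J)+\chi(J)$, inequalities (9) and (10) give $S_{i+1}\le e^{-2c_1}S_i$.

Call a cell of level $m$ *typical* if $n\le m/10$. Suppose that $f$ vanishes outside the typical cells. By (8), $H(\Sigma^-,J)\le\sup_J|f|$ for $J$ of level $m$, so $S_0\le e^{2c_1m/5}$. The integral of $|f_{\Sigma^+}|^2$ over the typical cells of $\Sigma^-$ is then at most
$$e^{2c_1m/5}S_m\le e^{-c_1m}.$$
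Together with Lemma 2.3, this shows that for all $f,g$ bounded by $1$,
$$\Big|\iint e^{ibF(x,y)}g(x)f(y)\,d\nu^-d\nu^+\Big|\le e^{-c_1m/2}+2e^{-c'm}.$$
For fixed $x',y'$, the integral of $e^{ib\Delta}$ in $(x,y)$ has this form. Since $m\ge\log(C_1|b|)/(2T_0)$, the decay follows. Theorem 2.1 gives the mixing. ∎

## 3 Geodesic flows

**Theorem 3.1.** *Let $M$ be a strongly positive recurrent manifold of type (H) or (S), or any surface of type (N). For every $\alpha\in(0,1]$ there are $C,c>0$ such that*
$$\Big|\int A\cdot B\circ g^t\,dm_\Gamma-\int A\,dm_\Gamma\int B\,dm_\Gamma\Big|\le C\|A\|_{C^\alpha}\|B\|_{C^\alpha}e^{-ct}$$
*for all $t\ge0$ and all bounded $\alpha$-Hölder functions $A,B$ on $T^1M$.*

We will code the flow by an SPR suspension with a conformally non-integrable roof. It suffices to treat $\alpha=1$. Indeed, on any metric space, an $\alpha$-Hölder function of norm $1$ is within $r^\alpha$ of a function with Lipschitz constant $r^{\alpha-1}$, and one takes $r=e^{-ct}$.

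### 3.1 A Markov rectangle

Choose a geodesic $\omega_0$ whose endpoints $\xi_0,\eta_0$ lie in the limit set and are not both fixed by a nontrivial element of $\Gamma$. We require that it pass through a point of negative curvature, which we take as $o=\omega_0(0)$. By the flat strip theorem, $\omega_0$ is the only geodesic from $\xi_0$ to $\eta_0$.

**Lemma 3.2.** *There are arbitrarily small open neighbourhoods $U\ni\xi_0$, $V\ni\eta_0$ such that the set*
$$\mathcal R=\{\gamma\ne1:\ \gamma V\subset V,\ \gamma^{-1}U\subset U\}$$
*has the following properties.*

1. *If $\gamma\ne1$, $\gamma U\cap U\ne\emptyset$ and $\gamma V\cap V\ne\emptyset$, then $\gamma\in\mathcal R$ or $\gamma^{-1}\in\mathcal R$.*
2. *As the neighbourhoods shrink, $\gamma o\to\eta_0$ uniformly in $\gamma\in\mathcal R$.*
3. *For products $w$ of $n$ elements of $\mathcal R$, the diameters of $wV$ and $w^{-1}U$ tend to $0$ uniformly as $n\to\infty$.*

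*Proof.* The statement only involves the action of $\Gamma$ on the compactification of $X$. In case (N) we may therefore replace the metric by a hyperbolic one. So assume that the curvature is at most $-1$, and use Bourdon's visual metric on $\partial X$ [Bo]. It satisfies
$$d(\gamma\eta,\gamma\eta')=e^{-(\beta(\gamma,\eta)+\beta(\gamma,\eta'))/2}d(\eta,\eta').\tag{12}$$
Let $U_k,V_k$ be the open balls of radius $kr$ about $\xi_0,\eta_0$. Let $\mathcal G$ be the set of $\gamma\ne1$ such that $\gamma U_3$ meets $U_3$ and $\gamma V_3$ meets $V_3$.

As $r\to0$, the geodesics from $U_3$ to $V_3$ converge to $\omega_0$. By discreteness and the choice of $\omega_0$, $\min_{\mathcal G}\|\gamma\|\to\infty$. An element of $\mathcal G$ maps one of these geodesics to another. So, after replacing $\gamma$ by $\gamma^{-1}$ if necessary, $\gamma o$ is close to $\eta_0$ and $\gamma^{-1}o$ is close to $\xi_0$. Call such an element *positive*.

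Take $r$ small. For positive $\gamma$, the functions $\beta(\gamma,\cdot)$ on $V_3$ and $\beta(\gamma^{-1},\cdot)$ on $U_3$ are then within $1$ of $\|\gamma\|$, and $\|\gamma\|\geq 10$. By (12), $\gamma$ contracts $V_3$ and $\gamma^{-1}$ contracts $U_3$, each by a factor at least $10$.

Consider the monoid $\mathcal S=\{\gamma:\gamma V_3\subset V_3,\ \gamma^{-1}U_3\subset U_3\}$. Its nontrivial elements lie in $\mathcal G$. They are positive, because $V_3$ cannot lie in a set of smaller diameter.

*Claim.* Let $\gamma_1,\dots,\gamma_k\in\mathcal S$ be distinct, with $\|\gamma_1\|$ minimal. If the sets $\gamma_iV_1$ have a connected intersection graph, their union lies in $\gamma_1V_2$.

We argue by induction on $k$. Remove $\gamma_1$, and consider a component of the remaining graph, with shortest element $\gamma'$. The union of its sets lies in $\gamma'V_2$ and meets $\gamma_1V_1$. Since $U_3\subset\gamma_1U_3\cap\gamma'U_3$, the element $\gamma''=\gamma_1^{-1}\gamma'$ belongs to $\mathcal G$. If its inverse were positive, the cocycle identity would give $\|\gamma_1\|\ge\|\gamma'\|+\|\gamma''\|-3>\|\gamma'\|$. So $\gamma''$ is positive. Then $\gamma''V_2$ has diameter less than $r$ and meets $V_1$, so it lies in $V_2$. This proves the claim.

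Let $V$ be the union of the sets $\gamma V_1$, $\gamma\in\mathcal S$, that can be joined to $V_1$ by a finite chain of intersecting sets of this form. By the claim, $V_1\subset V\subset V_2$. Since $\mathcal S$ is a monoid, $\gamma V\subset V$ whenever $\gamma\in\mathcal S$ and $\gamma V$ meets $V$. Define $U$ in the same way from the sets $\gamma^{-1}U_1$.

Let $\gamma$ be positive, with $\gamma V$ meeting $V$ and $\gamma U$ meeting $U$. The contraction shows that $\gamma\in\mathcal S$, and hence $\gamma\in\mathcal R$. This proves (1). Elements of $\mathcal R$ are positive, again by comparing diameters, and this gives (2) and (3). ∎

Fix $\epsilon\in(0,1/100)$ such that the curvature is negative on $B_{20\epsilon}$. Take $U,V$ so small that each pair in $\overline U\times\overline V$ is joined by a geodesic whose point of time coordinate $0$ lies in $B_{\epsilon/2}$. This geodesic is unique, by the flat strip theorem. For $\xi\in U$, $\eta\in\overline V$ and $\gamma\in\mathcal R$, the geodesic from $\xi$ to $\gamma\eta$ is near $\gamma o$ at time $\beta(\gamma,\eta)$. By Lemma 3.2(2) we may thus assume that $\beta(\gamma,\eta)\ge1$.

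Let $S$ be the set of unit vectors with endpoints in $U\times V$ and time coordinate $0$. By Lemma 3.2(1), $S$ embeds in $T^1M$, and the orbit of $(\xi,\eta)\in S$ meets $\gamma S$ at a positive time exactly when $\gamma\in\mathcal R$ and $\eta\in\gamma V$.

Let $\mathcal A$ be the set of elements of $\mathcal R$ which are not products of two elements of $\mathcal R$. If $\gamma,\gamma'\in\mathcal R$ are distinct and $\gamma V$ meets $\gamma'V$, then $\gamma^{-1}\gamma'$ or its inverse lies in $\mathcal R$. So the sets $aV$, $a\in\mathcal A$, are disjoint, and the first return map is $a^{-1}:U\times aV\to a^{-1}U\times V$.

For $z=(x,y)\in\mathcal A^{\mathbb Z}$, define $\xi(x)$ and $\eta(y)$ by
$$\{\xi(x)\}=\bigcap_nz_{-1}^{-1}\cdots z_{-n}^{-1}\overline U,\qquad\{\eta(y)\}=\bigcap_nz_0\cdots z_n\overline V,$$
and put $\tau(ay)=\beta(a,\eta(y))$. Let $\omega_z$ be the geodesic from $\xi(x)$ to $\eta(y)$, parametrized by its time coordinate. The map $\pi(z,u)=\dot\omega_z(u)\bmod\Gamma$ intertwines $\phi^t$ and $g^t$. At the $j$-th crossing of the roof, $\omega_z$ is within $\epsilon/2$ of $z_0\cdots z_{j-1}o$.

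### 3.2 The coding is strongly positive recurrent

We first record an estimate on Jacobi fields. Let the curvature be at most $-k<0$ on $B_{20\epsilon}$, and put $\theta=1/\cosh(\epsilon\sqrt k)$. Suppose that a geodesic is within $10\epsilon$ of $\Gamma o$ at times $t_j$, with $t_{j+1}-t_j\ge1/2$. If $Y$ is a normal Jacobi field along it, then $|Y|$ is convex and $|Y|''\ge k|Y|$ on $[t_j-\epsilon,t_j+\epsilon]$. Hence
$$|Y(t_j)|\le\theta\max\big(|Y(t_{j-1})|,|Y(t_{j+1})|\big).\tag{13}$$

**Lemma 3.3.** *The function $\tau$ is a roof, and $\|A\circ\pi\|\le C\|A\|_{\mathrm{Lip}}$ for every bounded Lipschitz function $A$ on $T^1M$.*

*Proof.* Suppose that $z_i=z'_i$ for $|i|\le n$, and let $\eta,\eta'$ be the forward endpoints. We show that
$$d(\omega_z(0),\omega_{z'}(0))\le C\theta^n.\tag{14}$$
We may assume that $n$ is large. The two geodesics are $\epsilon$-close at their crossings of index $\pm n$. Interpolate between the two segments by geodesic segments, which stay $\epsilon$-close to $\omega_z$ by convexity. By (13), the normal part of the variation field is $O(\theta^n)$ between the crossings $-1$ and $1$. So $\omega_{z'}$ passes within $C\theta^n$ of $\omega_z(0)$.

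Apply the same argument to segments issued from a point $q\in B_\epsilon$. The variation field now vanishes at $q$, so its norm is nondecreasing, and (13) shows that the angle at $q$ between $\eta$ and $\eta'$ is $O(\theta^n)$. These angles bound the gradient of $\beta_\eta(o,\cdot)-\beta_{\eta'}(o,\cdot)$ on $B_\epsilon$. So the point of $\omega_{z'}$ found above has time coordinate $O(\theta^n)$, and (14) follows.

Now apply (14) at the crossings $0$, $1$ and $2$. The return times of $z$ and $z'$ differ by $O(\theta^n)$. Since $\tau$ does not depend on the past, it is a roof. By convexity the two geodesics are $O(\theta^n)$-close on $[0,\tau+1]$. The curvature being bounded, so are their tangent vectors on $[0,\tau]$. ∎

By Poincaré recurrence, almost every point of $S$ returns infinitely often in both directions. The normalized transverse measure therefore defines an invariant probability $\nu$ on $\mathcal A^{\mathbb Z}$, and
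$$\nu[w]\asymp\lambda(wV)\asymp e^{-h\tau(w)},\qquad\tau(w)=\|w\|+O(1).$$
In particular the suspension has entropy $h$. By ergodicity, $\pi$ maps the suspension of $\nu$ to $m_\Gamma$. The laws of $\xi(x)$ and $\eta(y)$ are equivalent to $\lambda|_U$ and $\lambda|_V$.

**Proposition 3.4.** *The suspension flow is SPR.*

*Proof.* Fix $R\geq 1$ so large that Theorem 1.3(2) holds and that $\Gamma_R$ has critical exponent less than $h$. Call *return segment* a geodesic segment from $S$ to its first return. Let $\mathcal N$ be the set of elements $\gamma^{-1}\gamma'$ such that a return segment meets $\gamma B_R$ and then $\gamma'B_R$. We first show that
$$e_j:=\sum_{g\in\mathcal N,\ j\le\|g\|<j+1}e^{-h\|g\|}\longrightarrow0.\tag{15}$$

Let $W$ be a small neighbourhood of $\dot\omega_0(0)$ and let $D$ be large. Let $g\in\mathcal N$, and consider a ray from $o$ which meets $gB_R$. We claim that it has no tangent vector in $\Gamma W$ at the times in $[D,\|g\|-D]$.

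Suppose that it has one, and translate it into $W$. A translate of the return segment then passes within $2R$ of two points of the translated ray, lying at least $D-R$ behind and ahead of that vector. By hyperbolicity, if $W$ is small and $D$ is large, the geodesic carrying this segment has its endpoints in $U\times V$. It thus crosses $S$ at an interior point of the return segment, which is impossible.

On the other hand, $\lambda$-almost every ray from $o$ enters $\Gamma W$ at arbitrarily large times. Indeed, by ergodicity, it stays at bounded distance from a geodesic whose forward orbit accumulates on $\dot\omega_0(0)$ modulo $\Gamma$. Any limit of the corresponding translates of the ray is at bounded distance from $\omega_0$, and hence is $\omega_0$.

So the union of the shadows of the balls $gB_R$, for $g$ in the sum (15), has measure tending to $0$. These shadows have bounded overlap, since $\Gamma$ is discrete. Theorem 1.3(2) gives (15).

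Now fix a large $T$. For $a\in\mathcal A$, take a return segment from $S$ to $aS$, and put $t_0=0$. As long as $t_i+T$ is less than its length, let $t_i'\le t_i+T\le t_{i+1}$ be the closest times at which the segment lies in $\Gamma B_R$. This gives a factorization
$$a=g_0g_0'\cdots g_{k-1}g_{k-1}'g_k.$$
Here $\|g_i\|\le T+2R$ for all $i$. For $i<k$ we have $g_i\in\mathcal N$, $g_i'\in\Gamma_R$ and $\|g_i\|+\|g_i'\|\ge T-2R$. Moreover
$$\|a\|\ge\sum_{i<k}\big(\|g_i\|+\|g_i'\|-4R\big)-1.$$

Let $Q(s)$ be the sum of $e^{-s(\|g\|+\|g'\|-4R)}$ over all pairs $(g,g')$ satisfying these conditions. For $s$ near $h$,
$$\sum_{a\in\mathcal A}e^{-s\|a\|}\le C_T\sum_{k\ge0}Q(s)^k.$$
By the choice of $R$, the function $Q$ is finite and continuous near $h$, and
$$Q(h)\le C\sum_{j\le T+2R}e_j\,e^{-c(T-j)}.$$
By (15), this is less than $1$ for large $T$. Then $Q(s)<1$ for some $s<h$. ∎

It remains to verify Definition 2.2. The cocycle identity gives $F(v,y)=\beta_{\eta(y)}(v^{-1}o,o)-\beta_{\eta(y_*)}(v^{-1}o,o)$. So $\Delta$ is the cross-ratio
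$$\Delta=\lim\big(d(p,q)-d(p,q')-d(p',q)+d(p',q')\big),\tag{16}$$
where $p,p',q,q'$ tend to $\xi(x),\xi(x'),\eta(y),\eta(y')$.

### 3.3 Hyperbolic manifolds

*Proof of Theorem 3.1 in case (H).* Take $\ell(w)=\|w\|$. Since $\|w\|=\tau(w)+O(1)$, condition (6) holds.

Use the ball model centred at $o$. As $\xi_0=-\eta_0$, the affine span $E$ of the limit set is a linear subspace. The part of the limit set lying in $U$ also spans $E$ affinely. Indeed, a power of a suitable loxodromic element moves a finite spanning subset into $U$, and Möbius maps preserve the dimension of the affine span of a subset of the sphere. Therefore the $L^1$ norm for the law of $\xi(x)$ is a norm on the finite-dimensional space of affine functions on $E$.

Put $\zeta=w\eta(y)$ and $\zeta'=w\eta(y')$. By (12),
$$|\zeta-\zeta'|\asymp e^{-\|w\|}|\eta(y)-\eta(y')|.$$
Formula (16) reads
$$\Delta_w=\psi(\xi)-\psi(\xi'),\qquad\psi(\xi)=\log\frac{|\xi-\zeta|^2}{|\xi-\zeta'|^2}.$$
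Since $U$ and $V$ are far apart, $|\psi|\le C|\zeta-\zeta'|$. This is the first half of (7).

Fix $\xi'$ and put $r=e^{\psi(\xi')}$, so that $r\asymp1$. Then
$$|\Delta_w|\asymp\big||\xi-\zeta|^2-r|\xi-\zeta'|^2\big|=2\big|1-r-\langle\xi,\zeta-r\zeta'\rangle\big|.$$
Since $\zeta-r\zeta'\in E$, the integral of this quantity in $\xi$ is at least
$$c\big(|1-r|+|\zeta-r\zeta'|\big)\ge c|\zeta-\zeta'|.$$
Integrating in the other variables gives the second half of (7). We conclude with Theorem 2.4 and Lemma 3.3. ∎

### 3.4 Surfaces

A return segment may spend a long time in almost flat regions, where the growth of Jacobi fields is hard to compare between neighbouring geodesics. We first change the alphabet so that such stretches lie far from the ends of every word.

Put $\bar\tau(a)=\sup_{[a]}\tau$, and extend $\bar\tau$ additively to words. Given $P>0$, call a word *balanced* if all its prefixes and suffixes $v$ satisfy $\bar\tau(v)\le P|v|$. Products of balanced words are balanced. Let $\mathcal A'$ be the set of nonempty balanced words which are not products of two nonempty balanced words.

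**Lemma 3.5.** *For large $P$, inducing gives an SPR coding of $(g^t,m_\Gamma)$ with alphabet $\mathcal A'$, which satisfies (1) and Lemma 3.3.*

*Proof.* Let $E=E^-\times E^+$ be the set of sequences such that the inequality $\bar\tau(v)\le P|v|$ holds for all suffixes of the past and all prefixes of the future. By the maximal ergodic inequality, $\nu(E)>0$ for large $P$.

The word read between two consecutive visits to $E$ belongs to $\mathcal A'$. Conversely, a bi-infinite concatenation of words of $\mathcal A'$ visits $E$ exactly at the junctions of these words. So the first return map to $E$ is, up to a null set, the full shift on $\mathcal A'$. The cylinder of a word $w$ is $E^-\times wE^+$, whose measure is $\asymp e^{-h\tau(w)}$. The conclusions of Lemma 3.3 persist, by the same proof.

Let $w\in\mathcal A'$ have $n\ge2$ letters. Each of its $n-1$ interior junctions is an endpoint of a subword $v$ with $\bar\tau(v)>P|v|$. Among these subwords we can select disjoint ones which cover half of the junctions. A subword with $k$ letters covers $k+1\le2k$ junctions. Hence $\bar\tau(w)\ge P(n-1)/4$. For small $\varepsilon$, Proposition 3.4 gives
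$$\sum_{w\in\mathcal A',\,|w|=n}e^{-(h-\varepsilon)\tau(w)}\le e^{-\varepsilon P(n-1)/4}\sum_{|w|=n}e^{-h\tau(w)+2\varepsilon\bar\tau(w)}\le e^{-\varepsilon P(n-1)/4}C^n.$$
Here $C$ does not depend on $P$, so the sum over $n$ converges for large $P$. ∎

Let $I$ be the geodesic segment of length $2\epsilon$ centred at $o$ and orthogonal to $\omega_0$. Let $\hat U,\hat V$ be the smallest closed arcs near $\xi_0,\eta_0$ containing $U,V$. They satisfy $w\hat V\subset\hat V$ and $w^{-1}\hat U\subset\hat U$ for $w\in\mathcal R$. We may assume from the start that every geodesic from $\hat U$ to $\hat V$ crosses $I$ within $\epsilon/2$ of $o$, at an angle at least $\pi/4$. A geodesic from $\hat U$ to $w\hat V$ then crosses both $I$ and $wI$.

For $p\ne q$, let $J(p,q)$ be the value at $q$ of the solution of $j''+Kj=0$ along $[p,q]$ with $j=0$ and $j'=1$ at $p$. It is symmetric in $p,q$. Put $\ell(w)=\log J(o,wo)$ for nonempty $w$.

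**Lemma 3.6.** *For nonempty words $w$ over $\mathcal A'$, we have $J(p,q)\asymp e^{\ell(w)}$ on $I\times wI$. Moreover $\ell$ satisfies (6).*

*Proof.* Fix $q\in wI$ and move $p$ along $I$ with unit speed. Parametrize $[q,p]$ by $t\in[0,L]$, starting from $q$. Let $j$ and $\tilde\jmath$ be the solutions of the Jacobi equation with $j(0)=0$, $j'(0)=1$ and $\tilde\jmath(L)=0$, $\tilde\jmath'(L)=-1$. Their Wronskian is constant, which gives
$$J(p,q)=j\tilde\jmath\,\big(j'/j-\tilde\jmath'/\tilde\jmath\big).\tag{17}$$
Let $\partial$ denote the derivative along the variation. Variation of constants gives
$$\partial\log J=\frac{j'(L)}{j(L)}\,\partial L-\int_0^L\partial K(t)\,\frac{j(t)\tilde\jmath(t)}{J}\,dt.$$
The first term is bounded, since the curvature is bounded and $L\ge1/2$. By convexity, $j'/j\ge0$ and $-\tilde\jmath'/\tilde\jmath\ge1/(L-t)$. So (17) gives $j\tilde\jmath/J\le L-t$.

The variation field $Y$ is normal, vanishes at $q$, and satisfies $|Y(L)|\le1$. Since $w$ is balanced, the segment passes near at least $(L-t)/P-C$ successive orbit points between $p$ and the point of parameter $t$. By (13),
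$$|\partial K(t)|\le C|Y(t)|\le C\theta^{(L-t)/P}.$$
Hence $\partial\log J$ is bounded, uniformly in $w$. Using suffixes instead of prefixes, the same holds when $q$ moves. This proves the first assertion.

Next take a geodesic from $\hat U$ to $vw\hat V$. It crosses $I$, $vI$, $vwI$ at points $p,q,r$. Formula (17), applied to $[p,r]$ at the point $q$, shows that $J(p,r)/(J(p,q)J(q,r))$ is the sum of two nonnegative solutions of Riccati equations, evaluated at $q$. They are bounded above because the curvature is bounded. They are bounded below because the geodesic spends a time at least $\epsilon$ in curvature at most $-k$ on each side of $q$. So $\ell$ is additive up to a constant. Finally $\ell(a)\le C\|a\|\le C\tau(a)$, again because the curvature is bounded. ∎

*Proof of Theorem 3.1 in cases (S) and (N).* We use the alphabet $\mathcal A'$. By Crofton's formula, the absolute value of the cross-ratio (16) is a fixed multiple of the Liouville measure of the geodesics going from the arc $[\xi,\xi']\subset\hat U$ to the arc $[\eta,\eta']\subset\hat V$ (see [Ot]). In the coordinates $(p,q)\in I\times wI$, the Liouville measure is
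$$\frac{\sin\varphi_p\,\sin\varphi_q}{J(p,q)}\,dp\,dq,$$
where $\varphi_p,\varphi_q$ are the crossing angles. Lemma 3.6 gives $|\Delta_w|\le Ce^{-\ell(w)}$.

The laws of $\xi(x)$ and $\eta(y)$ have no atom. So there are nondegenerate arcs $U'\subset\hat U$ and $V'\subset\hat V$ such that, with positive probability, $[\xi,\xi']\supset U'$ and $[\eta,\eta']\supset V'$. It suffices to bound from below the Liouville measure of $U'\times wV'$.

Fix interior points $\xi_1\in U'$ and $\eta_1\in V'$. Let the geodesic from $\xi_1$ to $w\eta_1$ cross $I$ at $p_1$ and $wI$ at $q_1$. Suppose that $p\in I$ and $q\in wI$ are within $r$ of $p_1$ and $q_1$. By convexity, $[p,q]$ is $r$-close to $[p_1,q_1]$, so their tangent vectors at both ends are $Cr$-close.

The endpoint maps are uniformly continuous on the unit vectors based on $I$. Apply this at $p$, and at $q$ after translating by $w^{-1}$. For some $r>0$ independent of $w$, the geodesic through $p$ and $q$ then goes from $U'$ to $wV'$. By Lemma 3.6, these geodesics have measure at least $cr^2e^{-\ell(w)}$.

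This proves (7).Theorem 2.4 and Lemma 3.5 complete the proof. ∎

**Remark 3.7.** In Theorem 2.1 the hypothesis on $\Delta$ cannot simply be removed. The mixing flows of [Rue], which do not mix exponentially, have locally constant roofs over a finite alphabet; they are SPR and satisfy $\Delta\equiv0$. In variable curvature and dimension at least $3$, Sections 3.1 and 3.2 still apply to SPR manifolds with pinched negative curvature. However, the boundary action need not be conformal there, and we do not know whether $\int e^{ib\Delta}$ decays polynomially.
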